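# CM forms and the Tate conjecture for elliptic modular surfaces over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The universal elliptic curve over a modular curve has rank zero in characteristic zero. In characteristic $p$, Tate's conjecture predicts extra points attached to CM forms of weight 3. We prove that these points exist for every level and every odd prime of good reduction. Consequently, for every level and all $p$ outside a set of density zero, the elliptic modular surface satisfies Tate's conjecture over every finite field of definition of characteristic $p$. We also prove that the universal curve over the Igusa curve has geometric rank at least $h(-p)$ for $p\equiv3\pmod 4$, $p>3$.

## 1. Introduction

Throughout, $p$ is an odd prime and $k=\overline{\mathbf F}_p$.

Let $\Gamma$ be $\Gamma(N)$ with $N\ge3$, or $\Gamma_1(N)$ with $N\ge5$, and let $p\nmid N$. Let $Y_\Gamma\subset X_\Gamma$ be the modular curve, $E$ the universal elliptic curve, and $\mathcal E\to X_\Gamma$ the elliptic modular surface over $k$.

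The space $S_3(\Gamma)$ has a basis of forms $g(r\tau)$, where $r\in\mathbf Q_{>0}$ and $g$ is a newform of level dividing $N^2$. Call $g$ *supersingular at $p$* if the roots of $T^2-a_p(g)T+\chi_g(p)p^2$ are $p$ times roots of unity. A newform with complex multiplication (CM) by $K$ is supersingular at $p$ exactly when $p$ is inert in $K$.

Let $d(p)$ be the number of basis elements whose newform has CM and is supersingular at $p$. Call $p$ *exceptional* if some non-CM newform occurring in the basis is supersingular at $p$.

**Theorem A.**

1. For every $p\nmid 2N$, we have $\operatorname{rank}E(k(X_\Gamma))\ge 2d(p)$.
2. If $p$ is not exceptional, equality holds, and $\mathcal E$ satisfies Tate's conjecture over every finite field of definition. Tate's conjecture then also holds for divisors on any smooth projective model of any fibre power of $\mathcal E$, and in all codimensions for the fibre square.
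3. The exceptional primes have density zero.

In case 2, the Birch–Swinnerton-Dyer conjecture for $E$ follows, including finiteness of the Tate–Shafarevich group (see [U3]).

**Corollary.** Let $q>3$ be a prime with $q\equiv3\pmod4$ and $(p/q)=-1$. Then
$$\operatorname{rank}E(k(X(q)))\ge (q+1)\,h(-q),$$
with equality if $p$ is not exceptional. Hence every non-isotrivial elliptic curve $E'$ over a function field $F/k$ has rank at least $(q+1)h(-q)$ over $F(E'[q])$.

The method also works when $p$ divides the level.

**Theorem B.** Let $p>3$ and $p\equiv3\pmod 4$. Let $E_p/k(j)$ be the elliptic curve with invariant $j$ whose Hasse invariant is a square. Then $\operatorname{rank}E_p(k(j))\ge h(-p)$.

The curve $E_p$ exists and is unique, since twisting by $d$ multiplies the Hasse invariant by the odd power $d^{(p-1)/2}$. The universal curve over the Igusa curve of level $p$ is a base change of $E_p$, so it satisfies the same bound.

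### Previous results

The problem goes back to Shioda [S1, Appendix], who settled level 4 [S2]. The best results I know for general level are those of Lodh [Lo]. He proves Tate's conjecture for $\Gamma(N)$ over the prime field $\mathbf F_p$, for $p\equiv1\pmod N$ outside a set of density zero. He also proves it when the formal Brauer group has finite height. Neither case requires a point of infinite order.

Such points were known in special cases governed by K3 surfaces [AS, SS], and for analytic rank one (see [U2]). Ulmer [U1] expressed the $L$-function over Igusa curves by modular forms, exhibited central zeros, and verified the conjecture in examples. The recent results [HYZ, GY] concern geometric genus one, whereas $p_g(\mathcal E)=\dim S_3(\Gamma)$ is unbounded. The announced Tate conjecture for abelian varieties over finite fields [OA] does not apply, since the motive of $\mathcal E$ is not known to be abelian in general.

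What is new here is the existence of the points predicted by CM forms, with no restriction on level or analytic rank. I do not treat $p=2$, or the non-CM Tate classes at exceptional primes.

### Method

Wong [Wo] studies Tate's conjecture over $\mathbf Q$ for elliptic modular surfaces and their fibre squares. He bounds the Picard number above using the fibration and modular forms, and matches the bound with divisors through the Shioda–Tate formula. The count in §7 is similar, but in characteristic $p$ the divisors must first be found.

The fibre square supplies them. Viewed as $E\otimes O_K$ and multiplied by three CM elliptic curves, it deforms, up to isogeny, over a four-dimensional ball quotient. The classes of CM forms extend to this ball quotient (§5). Modulo $p$, at most two ample divisors cut it down to a supersingular family, where Tate's theorem on abelian varieties gives sections (§4). A Lefschetz theorem extends those sections back (§3).

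The theta construction follows ideas of Kazhdan, Shimura [Sm] and Borel–Wallach [BW]. Section 3 adapts Grothendieck's Lefschetz theory; de Jong and Morrow used hyperplane sections to reduce Tate's conjecture for divisors to surfaces [Mo]. Section 4 adapts the height stratification for K3 surfaces, due to Artin, Ogus and van der Geer–Katsura [GK].

## 2. Algebraic classes

Fix an odd prime $\ell\ne p$, put $\Lambda=\overline{\mathbf Q}_\ell$, and fix isomorphisms $\Lambda\cong\mathbf C\cong\overline{\mathbf Q}_p$. Tate's conjecture for divisors is independent of $\ell$. Varieties are irreducible and reduced.

For an abelian scheme $A/T$, let $\mathcal V=\mathcal V(A)$ be the lisse sheaf $T_\ell A\otimes\Lambda$. If $T$ is reduced and of finite type over $k$, there is a Kummer map
$$\kappa:A(T)\otimes\Lambda\to H^1(T,\mathcal V).$$
Call a class *algebraic* if it lies in the image of $\kappa$. Call it *Tate* if it lies in the sum of the generalized Frobenius eigenspaces whose eigenvalues are roots of unity. This does not depend on the finite field of definition. Algebraic classes are Tate, and pull-backs commute with projection to the Tate part.

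**Lemma 1.** The map $\kappa$ is injective. Moreover, suppose that $\xi\in H^1(T,\mathcal V)$ is Tate and that $f^*\xi$ is algebraic, where $f:T'\to T$ is either

(a) a proper surjection of reduced schemes, or

(b) a dominant, generically finite morphism of varieties.

Then $\xi$ is algebraic.

*Proof.* Any finite set of sections is defined on a model $T_0$ over a finite field. The group $A(T_0)$ is finitely generated by the Lang–Néron theorem, so $A(T_0)\otimes\Lambda$ injects into $H^1(T_0,\mathcal V)$. The kernel of $H^1(T_0,\mathcal V)\to H^1(T,\mathcal V)$ is the space of Frobenius coinvariants of $H^0(T,\mathcal V)$. It vanishes because $\mathcal V$ has weight $-1$. So $\kappa$ is injective.

(a) Write $f^*\xi=\kappa(s)$ and $T''=(T'\times_TT')_{\rm red}$. By injectivity, the two pull-backs of $s$ to $T''$ agree. Since $\Lambda$ is flat over $\mathbf Z$, the element $s$ is a linear combination of sections $t\in A(T')$ with the same property.

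The reduced image $Z\subset A$ of such a $t$ is proper over $T$, with one point in each geometric fibre. So $Z\to T$ is a finite universal homeomorphism, and some power $\mathrm{Fr}^m_T$ of absolute Frobenius factors through it. This gives a section of $A^{(p^m)}$ over $T$. Its image under Verschiebung pulls back to $p^mt$.

Thus $s=f^*s_0$ with $s_0\in A(T)\otimes\Lambda$. By proper cohomological descent, the kernel of $f^*$ on $H^1$ is a subquotient of $H^0(T'',\mathcal V)$, so it has weight $-1$. The Tate class $\xi-\kappa(s_0)$ lies in this kernel, and therefore vanishes.

(b) Write $f^*\xi=\sum_{i=1}^r c_i\kappa(s_i)$. Let $T_1$ be the normalization in $k(T')$ of the closure of the image of $(s_1,\dots,s_r):T'\to A^r$. Then $T_1\to T$ is proper and surjective, and the $s_i$ are defined on $T_1$. The equality $\xi=\sum c_i\kappa(s_i)$ holds on a dense open subset of $T_1$. By normality, the fundamental group of that subset surjects onto $\pi_1(T_1)$, so the equality holds on $T_1$. Apply (a). ∎

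## 3. A Lefschetz theorem

**Proposition 2.** Let $\overline Y/k$ be a normal projective variety of dimension $d\ge3$, and $D$ an ample effective Cartier divisor. Let $Y\supset D$ be open, and $A/Y$ a projective abelian scheme. If a Tate class $\xi\in H^1(Y,\mathcal V)$ is algebraic on $D_{\rm red}$, then it is algebraic.

*Proof.* Replacing $D$ by a multiple, assume that $\overline Y\subset\mathbf P^r$ and that $D$ is cut out by a linear form $t$. Let $I$ be its ideal and $D_m=V(I^m)$.

*Step 1. For $m\gg0$, every section of $A$ over $D_m$ extends to $D_{m+1}$.*

Extend $\operatorname{Lie}A$ to a reflexive sheaf $\mathfrak g$ on $\overline Y$. For $m<m'\le2m$, the obstruction to extending from $D_m$ to $D_{m'}$ lies in
$$O(m,m')=H^1(\mathfrak g\otimes I^m/I^{m'}).$$
The obstructions are compatible as $m'$ varies. It therefore suffices to show that $O(m,2m)\to O(m,m+1)$ is zero.

As $\mathfrak g$ satisfies Serre's condition $S_2$, we have $H^1(\mathfrak g(-m))=0$ for $m\gg0$. Hence
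$$O(m,m')=\ker\big(t^{m'-m}:H^2(\mathfrak g(-m'))\to H^2(\mathfrak g(-m))\big).$$
Put $\mathcal G=\mathcal Ext^{r-2}_{\mathbf P^r}(\mathfrak g,\omega_{\mathbf P^r})$. At a point of $\overline Y$ whose closure has dimension $e\ge1$, the projective dimension of $\mathfrak g$ over $\mathcal O_{\mathbf P^r}$ is at most
$$r-e-\min(2,d-e)\le r-3.$$
So $\mathcal G$ has finite length.

For $m\gg0$, Serre duality identifies $H^2(\mathfrak g(-m))^\vee$ with $H^0(\mathcal G(m))$. After trivializing $\mathcal O(1)$ near the support of $\mathcal G$, the dual of our map is
$$t^{m-1}:\mathcal G/t\mathcal G\to\mathcal G/t^m\mathcal G.$$
It is zero for large $m$, since then $t^{m-1}\mathcal G=t^m\mathcal G$.

*Step 2. Each $s\in A(D_{\rm red})$ has a nonzero multiple that extends to a neighbourhood of $D$.*

Across a square-zero thickening, the obstruction is additive in $s$ and lies in a $k$-vector space. So some $p^bs$ extends to a $D_m$ as in Step 1. It then extends to a section $\hat s$ over the formal completion $\hat Y$ along $D$.

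By Hironaka–Matsumura [HM, Theorems 2.7 and 3.3], every formal-rational function on $\hat Y$ is a rational function on $Y$. (Their theorems give this for a hyperplane in $\mathbf P^d$ and its preimage under a finite surjection. Apply them to a finite linear projection of $\overline Y$.)

Embed $A$ in a projective space. The ratios of the coordinates of $\hat s$ then define a rational map on $Y$. It is regular at each $y\in D$, because $\mathcal O_{Y,y}\to\mathcal O_{\hat Y,y}$ is faithfully flat. Its completion is $\hat s$, so near $D$ it is a section of $A$.

*Step 3.* By Step 2 there are an open $U\supset D$ and $s\in A(U)\otimes\Lambda$ such that $\xi-\kappa(s)$ vanishes on $D$.

A connected finite étale cover of $U$ extends by normalization to a finite cover of $\overline Y$. The preimage of $D$ there is ample, hence connected. So $\pi_1(D)\to\pi_1(U)$ is surjective, and restriction is injective on $H^1$. Thus $\xi|_U=\kappa(s)$. Apply Lemma 1(b). ∎

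## 4. Unitary families

In §§4–6, $K\subset\mathbf C$ is an imaginary quadratic field in which $p$ is inert or ramified. Write $O=O_K=\mathbf Z[a]$. Let $\iota$ denote the maps from $O$ to $\overline{\mathbf Z}_p$ and to $k$, and put
$$\epsilon=a\otimes1-1\otimes\iota(a).$$
Let $W=W(k)$, with Frobenius $\sigma$, and let $\mathfrak P=\ker(O\otimes W\to k)$. In both the inert and ramified cases, $\mathfrak P\,\sigma(\mathfrak P)=(p)$ and $\sigma^2(\mathfrak P)=\mathfrak P$.

A *unitary family* is a normal variety $Y/k$ with a principally polarized abelian scheme $A/Y$ of relative dimension 5 and an action of $O$, such that:

* the Rosati involution induces complex conjugation on $O$;
* $\epsilon$ has rank at most one on every fibre of $\operatorname{Lie}A$;
* the map from $Y$ to the coarse moduli space $\mathcal A_5$ is finite.

**Theorem 3.** For a unitary family of dimension 4, every Tate class in $H^1(Y,\mathcal V)$ is algebraic.

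Let $\overline Y$ be the normalization in $k(Y)$ of the closure of the image of $Y$ in the minimal compactification $\mathcal A_5^*$. We use two standard facts.

* The variety $\mathcal A_5^*$ is projective, and a power of $\omega=(\det\operatorname{Lie}A)^{-1}$ extends to an ample bundle on it. The limit point of a semiabelian degeneration is determined by its polarized abelian part [FC, V.2.3].
* The locus of $p$-rank zero in $\mathcal A_5$ is proper [Oo].

We use covariant Dieudonné modules $\mathbb D$, with $\operatorname{Lie}=\mathbb D/V\mathbb D$. Over $k$, the Dieudonné module of an abelian variety with $O$-action is free over $O\otimes W$. Indeed, this ring is either a discrete valuation ring or a product of two such rings exchanged by $\sigma$.

**Lemma 4.** In any unitary family, the set $\Sigma=\{y:\epsilon\operatorname{Lie}A_y=0\}$ and the boundary $\overline Y\setminus Y$ are finite.

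*Proof.* Let $B$ be an abelian variety with $O$-action and $\epsilon\operatorname{Lie}B=0$. Then $\mathfrak P\mathbb D\subset V\mathbb D$, and equality holds by comparing colengths. Hence $V^2\mathbb D=p\mathbb D$, so $B$ is superspecial. There are finitely many principally polarized superspecial varieties of each dimension. Thus $\Sigma$ is finite.

A boundary point is the limit of a $k((t))$-point of $Y$ with semistable reduction. Let $G$ be the connected special fibre of its Néron model, with torus $T\ne0$ and abelian part $B$. The condition $\wedge^2\epsilon=0$ persists on $\operatorname{Lie}G$. The cocharacter group of $T$ is a nonzero projective $O$-module, so $\epsilon\operatorname{Lie}T\neq0$. Therefore $\epsilon\operatorname{Lie}G\subset\operatorname{Lie}T$, and $\epsilon\operatorname{Lie}B=0$. So $B$ is superspecial, which leaves finitely many boundary points. ∎

On $Y^\circ=Y\setminus\Sigma$, the image $\mathcal L=\epsilon\operatorname{Lie}A$ is a line subbundle.

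We work on the perfection of $Y^\circ$. Over an affine open $\operatorname{Spec}R$ of the perfection, the Dieudonné module $\mathbb D$ of $A$ is locally free of rank 5 over $O\otimes W(R)$. Sections and isomorphisms of line bundles descend from the perfection after raising to a $p$-power.

**Lemma 5.** The bundle $\omega\otimes\mathcal L^2$ is torsion in $\operatorname{Pic}Y^\circ$.

*Proof.* The bundle $H=\mathbb D/p\mathbb D$ is symplectic, and $\mathrm{Fil}=\ker(H\to\operatorname{Lie}A)$ is Lagrangian. The subbundle $\epsilon H$ has rank 5. It is also Lagrangian, because $(\bar a-\iota(a))(a-\iota(a))=0$.

So the image of $\mathrm{Fil}$ in $P=H/\epsilon H$ is dual to $\epsilon H/(\epsilon H\cap\mathrm{Fil})=\mathcal L$. The exact sequence
$$0\to\mathcal L^{-1}\to P\to(\operatorname{Lie}A)/\mathcal L\to0$$
gives $\omega\otimes\mathcal L^2\cong(\det P)^{-1}$.

Now $\det P=\Delta/\mathfrak P\Delta$, where $\Delta=\bigwedge^5_{O\otimes W(R)}\mathbb D$. At each geometric point $\operatorname{coker}F$ has length 5, so $\wedge^5F^2$ has image $p^5\Delta$. Hence $p^{-5}\wedge^5F^2$ is a $\sigma^2$-linear automorphism of $\Delta$. It follows that $(\det P)^{p^2}\cong\det P$. ∎

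### Hasse invariants

Let $A_0$ be the elliptic curve $\mathbf C/O$, with its good model over $\overline{\mathbf Z}_p$. Its reduction is supersingular. The Dieudonné module $\mathbb D_0$ of the reduction has an $O\otimes W$-generator $e$, and $V\mathbb D_0=\mathfrak Pe$. Put
$$M=\operatorname{Hom}_{O\otimes W}(\mathbb D_0,\mathbb D),\qquad u(x)=V^{-1}xV\in M[1/p].$$
Then $M$ has rank 10 over $W(R)$, the operator $u$ is $\sigma$-linear, and $pu$ preserves $M$. The slopes of $u$ are those of $A$ minus $1/2$, so they are symmetric about $0$.

The map $M\to\mathcal L$, $x\mapsto\epsilon x(e)$, is surjective. Its kernel is
$$M^1=\{x:x(V\mathbb D_0)\subset V\mathbb D\}=\{x:ux\in M\}.$$

Put $\varphi_h=pu^h$. The map $\varphi_1$ preserves $M$ and $M^1$. Whenever $\varphi_h$ preserves both, it induces a $p^h$-linear endomorphism of $\mathcal L$, that is, a section $b_h$ of $\mathcal L^{1-p^h}$. If $b_h=0$, then
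$$\varphi_{h+1}M=u\varphi_hM\subset uM^1\subset M,\qquad \varphi_{h+1}M^1=\varphi_huM^1\subset \varphi_hM\subset M^1,$$
so $b_{h+1}$ is defined. This construction commutes with base change.

The *height* of a geometric point is the first $h$ with $b_h\neq0$ there, or $\infty$ if there is none.

**Lemma 6.** The height is $2$, $4$ or $\infty$. Points of height greater than 2 have $p$-rank zero. Points of height $\infty$ are supersingular.

*Proof.* If the height is infinite, then $pu^h$ preserves $M$ for all $h$. So all slopes of $u$ are nonnegative, hence zero by symmetry.

Suppose the height $h$ is finite. Then $pu^h$ preserves $M$ and is not topologically nilpotent. So the least slope of $u$ is $-1/h$, and its multiplicity is a multiple of $h$.

Since $M^1$ has colength one, $p\wedge^ju$ preserves $\bigwedge^jM$ for every $j$. The negative slopes therefore have sum at least $-1$. Hence the part of slope $-1/h$ has dimension exactly $h$.

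This part is a simple isocrystal. Its endomorphism algebra is a central division algebra of degree $h$ over $\mathbf Q_p$, and it contains the quadratic field $K\otimes\mathbf Q_p$. So $h$ is even. Symmetry gives $2h\le10$. Finally, if $h=4$, all slopes of $A$ lie in $[1/4,3/4]$. ∎

*Proof of Theorem 3.* We prove the assertion successively for unitary families of

1. generic height $\infty$ and positive dimension;
2. generic height 4 and dimension at least 3;
3. generic height 2 and dimension at least 4.

In case 1, $Y$ is projective because it has $p$-rank zero. The geometric generic fibre of $A$ is isogenous to $B=A_{0,k}^5$ [Oo]. By de Jong's theorem there is a smooth projective alteration $Z\to Y$ over whose function field the isogeny is defined. The isogeny extends over $Z$ by normality. Thus
$$H^1(Z,\mathcal V)\cong\operatorname{Hom}\big(\mathcal V(\operatorname{Alb}Z),\mathcal V(B)\big).$$
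By Tate's theorem [Ta], Frobenius is semisimple on this space and its Tate part is $\operatorname{Hom}(\operatorname{Alb}Z,B)\otimes\Lambda$. That part is spanned by Kummer classes of morphisms $Z\to B$. Apply Lemma 1.

In cases 2 and 3, let $h$ be the generic height. Then $b_h$ is defined on the whole perfection of $Y^\circ$ and is nonzero. By Lemma 5, a power of it is a section over $Y^\circ$ of an ample bundle on $\overline Y$. By Lemma 4 and normality, the section extends to $\overline Y$. Let $D$ be its divisor.

The set $D\cap Y^\circ$ is dense in $D$, and its points have height greater than $h$. They have $p$-rank zero, so $D\subset Y$.

The normalizations of the components of $D$ are unitary families of dimension $\dim Y-1$ and larger generic height. They fall under an earlier case. By Lemma 1(a), every Tate class on $Y$ is therefore algebraic on $D_{\rm red}$. Proposition 2 finishes the proof. ∎

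## 5. Extending CM forms to a ball quotient

Write $\mathbf e(x)=e^{2\pi ix}$. For $c\in\mathbf Q_{>0}$ and $\alpha_0\in O\otimes\mathbf Z_{(p)}$, put
$$f_{c,\alpha_0}(\tau)=\sum_{\alpha\in\alpha_0+O}\bar\alpha^2\,\mathbf e(c\alpha\bar\alpha\tau).$$
Let $\mathcal T_K$ be the span of these cusp forms of weight 3.

Let $\psi$ be a Hecke character of $K$ of infinity type $\alpha\mapsto\alpha^2$ and conductor $\mathfrak f$ prime to $p$. Let $g_\psi=\sum\psi(\mathfrak a)\mathbf e(N\mathfrak a\,\tau)$ be its CM form. Then
$$g_\psi(r\tau)\in\mathcal T_K\qquad(r\in\mathbf Q_{>0}).\tag{1}$$
To see this, choose integral ideals $\mathfrak b$, prime to $p\mathfrak f$, representing the ideal classes. Write $\mathfrak a=\alpha\mathfrak b^{-1}$, split the sum according to $\alpha$ modulo $N(\mathfrak b\mathfrak f)$, rescale, and replace $\alpha$ by $\bar\alpha$.

For a cusp form $f$ of weight 3, let $[f]$ be its Eichler–Shimura class. It is represented by $f(\tau)\,d\tau\otimes dw$, where $w$ is the coordinate on $E_\tau=\mathbf C/(\mathbf Z+\tau\mathbf Z)$. Over $\mathbf C$, we identify the first cohomology of a principally polarized abelian scheme with $\mathcal V$.

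### The ball quotient

Fix $c$ and $\alpha_0$. Put $(\alpha,\beta)_c=c\operatorname{Tr}(\alpha\bar\beta)$, and let $O^\sharp$ be the dual lattice of $O$. Give $L_1=O^\sharp\oplus O$ the unimodular alternating form
$$\langle(u,v),(u',v')\rangle=(u,v')_c-(u',v)_c.$$
For $\tau$ in the upper half-plane, the map $(u,v)\mapsto u-\tau v$ embeds $L_1$ as a lattice in $K\otimes\mathbf C$. The quotient is a principally polarized abelian surface with $O$-action, isogenous to $E_\tau^2$.

Let $L=L_1\oplus H_1(A_0^3,\mathbf Z)$, with the product polarization. Write $L\otimes\mathbf C=L_+\oplus L_-$, where $K$ acts on $L_+$ by its inclusion in $\mathbf C$. Both summands are Lagrangian, so $L_-=L_+^\vee$.

The associated Hermitian form has signature $(4,1)$. The polarized $K$-stable complex structures on $L$ are parametrized by the ball $\mathbb B$ of negative lines in $L_+$. The kernel of $L\otimes \mathbf C\to\operatorname{Lie}$ is the sum of the line and its annihilator in $L_-$.

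For $n\ge3$, let $G(n)$ be the group of $O$-linear isometries of $L$ that are trivial modulo $n$. The quotient $G(n)\backslash\mathbb B$ carries a universal abelian scheme $A$. Elements of $G(n)$ have determinant 1 on $L_+$, since this determinant is a root of unity congruent to 1 modulo $n$.

**Proposition 7.** There are an integer $n\ge3$ prime to $p$, a subgroup $G'\subset G(n)$ of index at most 2, and a class $\eta\in H^1(G'\backslash\mathbb B,\mathcal V(A))$ with the following property. For every sufficiently small $\Gamma'$ of finite index in $\mathrm{SL}_2(\mathbf Z)$, there are a morphism $i:Y_{\Gamma'}\to G'\backslash\mathbb B$ and a homomorphism $\phi:i^*A\to E$ such that $i^*A$ is isogenous to $E^2\times A_0^3$ and
$$\phi_*i^*\eta=[f_{c,\alpha_0}].$$

*Proof.* We may assume that $f_{c,\alpha_0}\ne0$.

*Coordinates.* Let $e_+\in K\otimes\mathbf C$ be the idempotent belonging to the inclusion of $K$. Choose a basis $e_1,\dots,e_4,e_0$ of $L_+$, with $e_1=(e_+,0)$ and $e_0=(0,e_+)$ in $L_1\otimes\mathbf C$, and with $e_2,e_3,e_4$ coming from $A_0^3$. Write $(x',x_0)\in\mathbf C^4\times\mathbf C$ for the coordinates, and $(y',y_0)$ for the dual coordinates on $L_-$.

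The hyperplane $x_0=0$ is orthogonal to the isotropic vector $e_1$, so it contains no negative line. Thus each point of $\mathbb B$ is spanned by a vector $(z,1)$. The family constructed above is the locus $z=(\tau,0,0,0)$.

Use the complex symplectic coordinates $\mathsf u=(x',-y_0)$ and $\mathsf v=(y',x_0)$. The kernel of the map to $\operatorname{Lie}$ is then $\mathsf u=Z(z)\mathsf v$, where
$$Z(z)=\begin{pmatrix}0&z\\ {}^tz&0\end{pmatrix}.$$
So $w=(w',w_0)=\mathsf u-Z(z)\mathsf v$ gives coordinates on $\operatorname{Lie}$, with $w'=x'-zx_0$.

*The theta function.* For $\gamma\in\mathrm{Sp}_{10}(\mathbf C)$ with lower blocks $C,D$, put $Q=CZ+D$ and
$$(\Phi|\gamma)(Z,w)=(\det Q)^{-1/2}\exp(-\pi i\,{}^twQ^{-1}Cw)\,\Phi(\gamma Z,{}^tQ^{-1}w).$$
Up to sign, this is an action on holomorphic germs. It preserves the heat equation
$$d_Z\Phi(\dot Z)=\frac1{4\pi i}\sum_{\mu,\nu}\dot Z_{\mu\nu}\,\partial_{w_\mu}\partial_{w_\nu}\Phi\qquad(\dot Z\text{ symmetric}).$$
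These identities are classical for real $\gamma$, and follow for complex $\gamma$ by analytic continuation.

Take a symplectic basis of $L$ consisting of dual bases of $O^\sharp$ and $O$, together with bases for the three copies of $A_0$. Let $\theta$ be Riemann's theta function with characteristic $(\alpha_0,0)$ on $L_1$ and zero on $A_0^3$. Choose $m$ prime to $p$ with $m\alpha_0\in O$, and put $n=8m^2$. The theta transformation formula [Ig, Ch. V] gives $\theta|\gamma=\pm\theta$ for integral $\gamma\equiv1\pmod n$.

Let $\beta\in\mathrm{Sp}_{10}(\mathbf C)$ convert $(\mathsf u,\mathsf v)$ into lattice coordinates, and put $\Theta=\theta|\beta$. This function is holomorphic for $Z$ near $Z(\mathbb B)$. It satisfies the heat equation, and $\Theta|\gamma=\pm\Theta$ for $\gamma\in G(n)$ written in the new coordinates. Define
$$q_{\mu\nu}(z)=\partial_{w_\mu}\partial_{w_\nu}\Theta(Z(z),0),\qquad \eta=\sum_{\mu,\nu=1}^4q_{\mu\nu}(z)\,dz_\mu\otimes(x_\nu-z_\nu x_0).$$
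Then $\eta$ is a holomorphic one-form on $\mathbb B$ with values in $(L\otimes\mathbf C)^\vee$.

*Closedness.* The heat equation gives
$$\partial_{z_\lambda}q_{\mu\nu}=\frac1{2\pi i}\,\partial_{w_0}\partial_{w_\lambda}\partial_{w_\mu}\partial_{w_\nu}\Theta(Z(z),0).$$
This is symmetric in $\lambda,\mu$, and $q_{\mu\nu}$ is symmetric in $\mu,\nu$. So $d\eta=0$.

*Invariance.* For $\gamma\in G(n)$, write $\gamma(z,1)=\delta\cdot(\gamma z,1)$. Let $J$ be the induced map $L_+/\mathbf C(z,1)\to L_+/\mathbf C(\gamma z,1)$ in the coordinates $w'$. Then
$$\det J=\delta^{-1},\qquad d(\gamma z)=\delta^{-1}J\,dz,\qquad {}^tQ^{-1}=\operatorname{diag}(J,\delta^{-1}).$$
In particular, $\det Q=\delta^2$.

Since $\gamma$ preserves $L_+$, the block $C$ sends $(w',0)$ to a vector $(0,*)$. Hence ${}^twQ^{-1}Cw=0$ when $w_0=0$. The transformation law becomes
$$\Theta(Z(\gamma z),(Jw',0))=\pm\,\delta\,\Theta(Z(z),(w',0)).$$
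Differentiating twice gives ${}^tJ\,q(\gamma z)J=\pm\delta\,q(z)$, and hence $\gamma^*\eta=\pm\eta$. So $\eta$ is invariant under a subgroup $G'$ of index at most 2.

*Restriction.* The group $\mathrm{SL}_2(\mathbf Q)$ acts on the columns $(u,v)\in L_1\otimes\mathbf Q$, and trivially on the other summand of $L\otimes\mathbf Q$. A sufficiently small $\Gamma'$ maps into $G'$. The map $\tau\mapsto(\tau,0,0,0)$ then defines $i$.

The matrix $\beta$ respects the two summands of $L$. On the first summand, it respects the two Lagrangians $u=0$ and $v=0$. The theta function of a product factors, and the genus-one theta constant with zero characteristic never vanishes. Therefore
$$\Theta\big(Z(\tau,0,0,0),(w_1,0,0,0,0)\big)=C_0\sum_{\alpha\in\alpha_0+O}\mathbf e(c\alpha\bar\alpha\tau+c\bar\alpha w_1)$$
with a constant $C_0\ne0$. So on this locus, $q_{11}$ is a nonzero constant multiple of $f_{c,\alpha_0}$.

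Choose a positive integer $b\in O^\sharp$. The map $\mathbf Z^2\to L_1$, $(u,v)\mapsto(bu,bv)$, defines a homomorphism $E\to i^*A$. It pulls $i^*\eta$ back to
$$b\,q_{11}\,d\tau\otimes(u-\tau v)=b\,q_{11}\,d\tau\otimes dw.$$
Let $\phi$ be the dual homomorphism, and rescale $\eta$. ∎

## 6. Reduction modulo $p$

Let $\mathcal U$ be smooth over $\overline{\mathbf Z}_p$. Let $\mathcal F$ be a lisse $\ell$-adic sheaf, or a finite locally constant sheaf of order prime to $p$. Smooth base change gives $\mathcal F\cong Rj_*j^*\mathcal F$, where $j$ is the inclusion of the generic fibre $\mathcal U_{\mathbf C}$. Hence, without any properness assumption,
$$H^*(\mathcal U,\mathcal F)\cong H^*(\mathcal U_{\mathbf C},\mathcal F).\tag{2}$$
Restriction to the special fibre defines $\operatorname{sp}:H^1(\mathcal U_{\mathbf C},\mathcal F)\to H^1(\mathcal U_k,\mathcal F)$. This map is functorial and Galois equivariant.

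**Theorem 8.** Let $\mathcal U/\overline{\mathbf Z}_p$ be a smooth curve with irreducible special fibre. Let $E/\mathcal U$ be an elliptic curve that is generically ordinary on $\mathcal U_k$. Suppose that $\mathcal U_{\mathbf C}$ is a dense open subset of $Y_\Gamma$, for some torsion-free congruence subgroup $\Gamma$, and that $E$ is the universal curve there.

Let $f\in S_3(\Gamma)\cap\mathcal T_K$, and let $\xi$ be $[f]$ or its complex conjugate. If $\operatorname{sp}\xi$ is Tate, then it is algebraic.

*Proof.* Write $f$ as a linear combination of forms $f_{c,\alpha_0}$, and choose $\Gamma'\subset\Gamma$ small enough for all of them in Proposition 7.

Normalize $\mathcal U$ in the function field of $Y_{\Gamma'}$. By the reduced fibre theorem [BLR], applied over a large finite extension of $\mathbf Q_p$, the special fibre is generically smooth. So an open subset of $Y_{\Gamma'}$ has a smooth model $\mathcal U'\to\mathcal U$ whose special fibre is irreducible and dominates $\mathcal U_k$.

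By Lemma 1(b), we may work on $\mathcal U'$ and shrink it around the generic point of $\mathcal U'_k$. It suffices to show that the Tate components of $\operatorname{sp}[f_{c,\alpha_0}]$ and $\operatorname{sp}\overline{[f_{c,\alpha_0}]}$ are algebraic. Fix $c$ and $\alpha_0$, and take $n,G',\eta,i,\phi$ from Proposition 7.

*The integral model.* Let $\mathcal M/\overline{\mathbf Z}_p$ be the moduli scheme of principally polarized abelian schemes with level $n$ structure and compatible $O$-action of signature $(4,1)$, subject to $\wedge^2\epsilon=0$ on $\operatorname{Lie}$. It is finite over the Siegel moduli scheme, and $G(n)\backslash\mathbb B$ is a component of $\mathcal M_{\mathbf C}$. We use the following facts [Pa, Theorem 4.5 and its proof; Kr, §§3–4].

* The scheme $\mathcal M$ is flat of relative dimension 4. It is smooth if $p$ is inert.
* If $p$ is ramified, it is smooth outside the finitely many points of $\mathcal M_k$ where $\epsilon\operatorname{Lie}=0$. At these points, $\mathcal M_k$ is étale locally the cone of symmetric $5\times5$ matrices of rank at most one and trace zero.

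Let $\mathcal S$ be the component of the smooth locus with generic fibre $G(n)\backslash\mathbb B$. By (2) with $\mathcal F=\mathbf Z/2$, the cover $G'\backslash\mathbb B$ extends to a finite étale cover $\mathcal S'\to\mathcal S$.

*Extending the map.* Since $i^*A$ is isogenous to $E^2\times A_0^3$, it has good reduction at the generic point of $\mathcal U'_k$. Its polarization, $O$-action and level structure extend there, as does $\phi$. The conditions on $\operatorname{Lie}$ persist by flatness.

The reduction is not supersingular, so it avoids the singular points of $\mathcal M_k$, which are superspecial. After shrinking, we obtain a morphism $\mathcal U'\to\mathcal S$. By normality it lifts to a morphism $i:\mathcal U'\to\mathcal S'$ extending the given one.

*Extending the class.* Let $Y'$ be the component of $\mathcal S'_k$ containing $i(\mathcal U_k')$. Let $Y$ be the normalization in $k(Y')$ of the corresponding component of $\mathcal M_k$. This is a unitary family of dimension 4. We claim that
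$$H^1(Y,\mathcal V)=H^1(Y',\mathcal V).$$
If $p$ is inert, then $Y=Y'$.

If $p$ is ramified, the map $v\mapsto v\,{}^tv$ is an étale double cover of the punctured matrix cone by the punctured quadric cone ${}^tvv=0$. The quadric is a hypersurface of dimension 4. By Grothendieck's purity theorem [SGA2, X.3.4], its punctured strict henselization at the origin is simply connected.

So the local fundamental groups at the finitely many points of $Y\setminus Y'$ have order at most 2. Since $\ell$ is odd and $Y$ is normal, the inclusion $j:Y'\to Y$ satisfies $j_*j^*A[\ell^m]=A[\ell^m]$ and $R^1j_*j^*A[\ell^m]=0$. The claim follows.

By Theorem 3, the Tate components of $\operatorname{sp}\eta$ and $\operatorname{sp}\bar\eta$ are algebraic on $Y'$. The map $\phi_*i^*$ preserves algebraic classes. It commutes with specialization, complex conjugation and projection to the Tate part. Applying it proves the theorem. ∎

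## 7. Proofs of Theorem A and the Corollary

The modular curve has good reduction at $p\nmid N$, and $\mathcal V$ is tame at the cusps. So specialization and the Eichler–Shimura isomorphism give
$$H^1_{\rm par}(Y_{\Gamma,k},\mathcal V)\cong S_3(\Gamma)\oplus\overline{S_3(\Gamma)}.$$
We apply Deligne's congruence relation [De], after pulling back to $Y_1(N^2)$. On the component belonging to a newform $g$, the Frobenius eigenvalues are roots of its Hecke polynomial divided by $p$. Supersingularity is unchanged when $g$ is replaced by its conjugate newform. Hence the Tate part is spanned by the classes $[g(r\tau)]$ and $\overline{[g(r\tau)]}$ with $g$ supersingular at $p$.

**Part 1.** Suppose that $g$ has CM by a field in which $p$ is inert. Its Hecke character has conductor prime to $p$. By (1) and Theorem 8, both $[g(r\tau)]$ and its conjugate specialize to algebraic classes. This gives $2d(p)$ independent classes in the image of $\kappa$, and so the rank is at least $2d(p)$.

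**Part 2.** Let $t$ be the rank of the subgroup of $\operatorname{NS}(\mathcal E)$ generated by the zero section and the fibre components. By the Leray spectral sequence, $H^2(\mathcal E,\Lambda(1))$ is the direct sum of the span of these classes and $H^1_{\rm par}$.

If $p$ is not exceptional, its Tate part has dimension $t+2d(p)$. The Shioda–Tate formula gives
$$t+2d(p)\le t+\operatorname{rank}E(k(X_\Gamma))=\operatorname{rank}\operatorname{NS}(\mathcal E)\le t+2d(p).$$
So equality holds, and divisors span the Tate part. Taking Galois invariants gives Tate's conjecture over each finite field of definition.

Let $E^r$ be the $r$-th fibre power over the affine curve $Y_{\Gamma,k}$. Its $H^2$ has Leray pieces $H^1(R^1)$ and $H^0(R^2)$. The monodromy is Zariski dense in $\mathrm{SL}_2$, so both pieces are spanned by pull-backs from $H^2(E)$ along the projections and their pairwise sums.

For a dense open immersion of smooth varieties, restriction on $H^2(-,\Lambda(1))$ has kernel spanned by divisors and cokernel of positive weights. So the property that divisors span the Tate part passes from $\mathcal E$ to $E$, then to $E^r$, and then to every smooth projective model of $E^r$. When $r=2$, hard Lefschetz gives the remaining case of codimension two.

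**Part 3.** Let $g$ be a non-CM newform. If it is supersingular at $p$, then
$$\frac{a_p(g)^2}{\chi_g(p)p^2}=2+\zeta+\zeta^{-1}$$
for a root of unity $\zeta$. Only finitely many such values lie in the coefficient field of $g$.

By Ribet [Ri], the Zariski closure of the image of the $\ell$-adic representation of $g$ contains $\mathrm{SL}_2$. So $\operatorname{tr}^2/\det$ is nonconstant on each of its components, and each level set has Haar measure zero in the image. Chebotarev's theorem [Se] gives density zero. Only finitely many $g$ occur. ∎

*Proof of the Corollary.* Rescaling $\tau$ identifies $S_3(\Gamma(q))$ with $S_3(\Gamma_0(q^2)\cap\Gamma_1(q))$. The only CM field that occurs is $\mathbf Q(\sqrt{-q})$, in which $p$ is inert. Put $h=h(-q)$.

There are $h$ Hecke characters of conductor 1 and the required infinity type, and each contributes two basis elements. There are $h(q-3)/2$ of conductor $(\sqrt{-q})$, namely $h$ for each nontrivial even character of $\mathbf F_q^\times$, and each contributes one. Thus $d(p)=h(q+1)/2$.

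Finally, over $F(E'[q])$, the curve $E'$ is the pull-back of $E$ along a dominant map to $X(q)$. ∎

## 8. Proof of Theorem B

Let $K=\mathbf Q(\sqrt{-p})$ and $h=h(-p)$. The $h$ Hecke characters $\psi$ of conductor 1 and infinity type $\alpha^2$ give independent forms
$$g_\psi\in S_3\big(\Gamma_0(p),(\tfrac{\cdot}{p})\big)\cap\mathcal T_K.$$

Let $\mathcal Y/\overline{\mathbf Z}_p$ be the Deligne–Rapoport model of the open modular curve for $\Gamma(3)\cap\Gamma_0(p)$. The group $G=\mathrm{SL}_2(\mathbf F_3)$ acts on it. Let $\chi$ be the quadratic local system on $\mathcal Y_{\mathbf C}$ obtained by applying the Legendre symbol to the monodromy of the universal subgroup of order $p$.

The classes $[g_\psi]$ and their conjugates span a subspace
$$P\subset H^1(\mathcal Y_{\mathbf C},\mathcal V\otimes\chi)^G$$
of dimension $2h$. The Galois representation of $g_\psi$ is induced from $\psi$. This character is unramified at $\mathfrak p=(\sqrt{-p})$, and $\psi(\mathfrak p)/p=-1$. Hence the specializations of classes in $P$ are Tate.

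We recall the structure of the special fibre [KM, Chs. 12–13]. It consists of two copies of $Y(3)_k$, crossing transversally at the supersingular points. Let $C_1,C_2$ be their ordinary loci. The universal curve restricts to $E$ on one and to $E^{(p)}$ on the other.

On each $C_i$, either the universal subgroup or its Cartier dual is the étale group $\ker(V:E^{(p)}\to E)$. This group is trivialized by a $(p-1)$-st root of the Hasse invariant. So $\chi$ extends over the smooth locus of $\mathcal Y$, and on $C_i$ it is defined by a square root of the Hasse invariant. That invariant has simple zeros, so $\chi|_{C_i}$ ramifies at every supersingular point.

The Milnor fibre at a node is an annulus. The system $\chi$ is nontrivial on it: otherwise, by normality, it would also be trivial on the two punctured branches. A nontrivial quadratic local system on an annulus has no cohomology, as $p$ is odd. So the nearby cycles of $\mathcal V\otimes\chi$ vanish at the nodes.

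The cusps form an étale divisor in the smooth locus of the compactification, and the sheaf is tame along it. Nearby cycles therefore compute the cohomology of the generic fibre [SGA7, XIII]. On each component, extension by zero and derived direct image agree at the supersingular points, because $\chi$ ramifies there. Thus specialization gives a $G$-equivariant isomorphism
$$H^1(\mathcal Y_{\mathbf C},\mathcal V\otimes\chi)\cong H^1(C_1,\mathcal V\otimes\chi)\oplus H^1(C_2,\mathcal V\otimes\chi).$$

Apply Theorem 8 to the double cover defined by $\chi$ of the open subscheme $\mathcal Y_{\mathbf C}\cup C_i$. Together with Lemma 1, it shows that the image of $P$ in each summand is algebraic for the $\chi$-twist of the universal curve. Since $\kappa$ is injective, these classes come from $G$-invariant sections.

Twisting $E$ by its Hasse invariant gives, $G$-equivariantly, the base change of $E_p$. So the groups of invariant sections are contained in $E_p(k(j))$ and $E_p^{(p)}(k(j))$. These two curves are isogenous, and therefore
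$$2h=\dim P\le2\operatorname{rank}E_p(k(j)).\qquad∎$$
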